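\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Sp{\mathbb{S}}
\def\T{\mathbb{T}}
\def\WC{W_{CR}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{On the Legendrian Willmore conjecture in $\mathbb{S}^5$ and the least Willmore energy in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every Legendrian torus in $\Sp^5$ has Willmore energy at least $4\pi^2/\sqrt3$, and that only the minimal hexagonal torus attains this value. The bound holds even for the smaller, CR invariant Willmore energy. For orientable Legendrian surfaces of each genus $g\geq2$ we show that both energies have infimum $8\pi$ and that the infimum is not attained. This settles the conjecture on Legendrian tori stated by Luo and, for orientable surfaces, the stronger conjectures of S.~H.~Wang and of Bernstein and Bhattacharya. It follows that the Harvey--Lawson cone has the least density among special Lagrangian cones in $\C^3$ with an isolated singularity.
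\end{abstract}

\section{Introduction}
Let $f:\Sigma\to\Sp^5\subset\C^3$ be a smooth Legendrian immersion of a closed connected surface. Denote by $A$ its second fundamental form, and put $S=|A|^2$ and $H=\frac12\operatorname{tr}A$. We study the \textbf{Willmore energy} and the \textbf{CR Willmore energy}
\begin{equation}
W(f)=\int_\Sigma(1+|H|^2)\,d\mu_f,\qquad
\WC(f)=\int_\Sigma\Big(1+\frac12|H|^2\Big)\,d\mu_f .
\end{equation}
Clearly $W\geq\WC$, and on minimal surfaces both are equal to the area. The first is invariant under the conformal group of $\Sp^5$, the second under its CR automorphism group (cf.~\cite{Wa}, \cite{BB}). For tori, the Gauss--Bonnet theorem identifies $W$ with the functional $\frac12\int(S-2|H|^2)$ used in \cite{Luo}.

\begin{defi}
The \textbf{hexagonal torus} is the flat minimal Legendrian torus
$$\T=\Big\{\tfrac1{\sqrt3}\big(e^{i\theta_1},e^{i\theta_2},e^{-i(\theta_1+\theta_2)}\big):\theta_1,\theta_2\in\R\Big\}\subset\Sp^5 .$$
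Its area is $4\pi^2/\sqrt3$.
\end{defi}

A Legendrian surface which is critical for $W$ under all variations is said to be Willmore Legendrian. Luo \cite{Luo} proved that a Willmore Legendrian sphere is equatorial, and that a closed Willmore Legendrian surface with $S\leq2$ is totally geodesic or a flat minimal torus. Luo and Sun \cite{LS} later showed that all complete Willmore Legendrian surfaces in $\Sp^5$ are minimal. These results leave open the conjecture, stated in \cite[Section 3.1]{Luo}, that $\T$ has the least Willmore energy of all Legendrian tori. The stronger conjecture for $\WC$ is due to S.~H.~Wang \cite{Wa}, and Bernstein and Bhattacharya \cite[Conjecture 1.5]{BB} extended it to surfaces of positive genus. Our two main theorems prove these conjectures for orientable surfaces. No Euler--Lagrange equation and no curvature pinching is assumed.

\begin{thm}\label{tori}
Let $f:T^2\to\Sp^5$ be a Legendrian immersion of a torus. Then
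$$W(f)\geq\WC(f)\geq\frac{4\pi^2}{\sqrt3}.$$
We have $\WC(f)=4\pi^2/\sqrt3$ if and only if $f$ is an embedding onto the image of $\T$ under a CR automorphism, and $W(f)=4\pi^2/\sqrt3$ if and only if $f$ is an embedding onto the image of $\T$ under a unitary map.
\end{thm}

\begin{thm}\label{higher}
Let $\Sigma$ be orientable of genus $g\geq2$. Then every Legendrian immersion $f:\Sigma\to\Sp^5$ satisfies
$$W(f)\geq\WC(f)>8\pi,$$
and there are Legendrian immersions of $\Sigma$ with $W$ arbitrarily close to $8\pi$.
\end{thm}

Since $8\pi>4\pi^2/\sqrt3$, the hexagonal torus is the minimizer among all orientable Legendrian surfaces of positive genus. For Willmore Legendrian surfaces we obtain the following extension of Luo's sphere theorem. It also confirms the least area conjecture \cite[Conjecture 1.6]{BB}.

\begin{cor}\label{gap}
A closed connected Willmore Legendrian surface in $\Sp^5$, in particular a minimal Legendrian one, is an equatorial sphere, or is unitarily congruent to $\T$, or has area greater than $4\pi^2/\sqrt3$. If its area is at most $8\pi$, it is a sphere or a torus.
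\end{cor}

The cone over $\T$ is the Harvey--Lawson cone \cite{HL}. The problem of finding the nontrivial special Lagrangian cone of least density in $\C^3$ is mentioned in \cite{MN2}.

\begin{cor}\label{cones}
A special Lagrangian cone in $\C^3$ which is smooth away from the origin and is not a plane has density at least $\pi/\sqrt3$. Equality holds only for unitary images of the Harvey--Lawson cone.
\end{cor}

The Willmore conjecture in $\Sp^3$ was proved by Marques and Neves \cite{MN1}. In higher codimension, after the work of Li and Yau \cite{LiY} and of Montiel and Ros \cite{MR} on special conformal classes, Ni and P.~Wang \cite{NW} recently obtained $W\geq2\pi^2$ for all tori in $\Sp^n$. As far as we know, this was also the best lower bound for general Legendrian tori. The Lagrangian analogues were settled by Lee and Yeon \cite{LeY} in $\C^2$ and by P.~Wang, Xie and Zhao \cite{WXZ} in $\C P^2$. The theorem of \cite{WXZ}, applied to the Hopf projection of a Legendrian torus, gives one third of the bound in Theorem \ref{tori}, because $\T$ covers the Clifford torus three times.

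\begin{rem}
Our proof of Theorem \ref{tori} follows the strategy of Ni and Wang \cite{NW}. We take from them the centre curve of a conformal torus, the inequalities (\ref{NWineq}), the study of the ellipse traced by the first harmonic of the centre curve, and the idea of mapping this curve to a sphere in order to apply Fenchel's argument. The main new ingredient is the inequality (\ref{flux}), which is special to Legendrian surfaces and is sharp on $\T$. The proof of Theorem \ref{higher} is topological. We show that an embedded Legendrian surface of genus at least two has four points on a complex line, in analogy with the classical quadrisecants of knots \cite{Pa}. Non-orientable Legendrian surfaces, which are never minimal, are not treated here.
\end{rem}

\textbf{Plan of the paper.} Section 2 collects the formulas we need. Theorem \ref{tori} is proved in Section 3, and Theorem \ref{higher} and the corollaries in Section 4. Two numerical lemmas are verified in the appendix.

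\section{Basic material}
\subsection{Legendrian surfaces}
We write $\langle z,w\rangle=\sum z_j\bar w_j$. An immersion $f:\Sigma\to\Sp^5$ is Legendrian if $\langle df,f\rangle=0$. Let $\Sigma$ be oriented and let $e_1,e_2$ be a positive orthonormal tangent frame. Then $(f,e_1,e_2)$ is a unitary basis of $\C^3$, and the Legendrian angle $\beta:\Sigma\to\R/2\pi\mathbb Z$ is defined by
$$e^{i\beta}=\det(f,e_1,e_2).$$
It satisfies $2H=i\,df(\nabla\beta)$ (cf.~\cite{HL}). Hence
\begin{equation}\label{energies}
\WC(f)=\int_\Sigma\Big(1+\frac18|\nabla\beta|^2\Big)d\mu_f,\qquad W(f)=2\WC(f)-\operatorname{Area}(f).
\end{equation}
For $c\in\C^3$ put $\phi=\langle f,c\rangle$. Expanding $c$ in the basis $(f,e_1,e_2)$ and using $\Delta f=-2f+2H$, we get
\begin{equation}\label{height}
|\nabla\phi|^2=|c|^2-|\phi|^2,\qquad \Delta\phi=-2\phi+i\nabla\beta\cdot\nabla\phi .
\end{equation}
If $p,q\in\Sigma$ have intrinsic distance $d$, then, uniformly in $p$,
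\begin{equation}\label{cubic}
1-\langle f(q),f(p)\rangle=\tfrac12|f(q)-f(p)|^2+iO(d^3).
\end{equation}
Indeed, for the image $z(t)$ of a unit speed geodesic we have $\langle z'(t),z(0)\rangle=\langle z'(t),z(0)-z(t)\rangle=-t+O(t^2)$.

\subsection{CR automorphisms}
Every CR automorphism of $\Sp^5$ is one of the maps
$$\Psi_c(z)=\frac{1}{1-\langle z,c\rangle}\Big(\sqrt{1-|c|^2}\,z+\frac{\langle z,c\rangle c}{1+\sqrt{1-|c|^2}}-c\Big),\qquad|c|<1,$$
followed by a unitary map (cf.~\cite[Chapter 2]{Ru}). The map $\Psi_c$ is a projective automorphism of the unit ball, with $\Psi_c(c)=0$ and complex Jacobian $(1-|c|^2)^2(1-\langle z,c\rangle)^{-4}$. On the contact hyperplanes it is complex linear and multiplies the metric by $(1-|c|^2)|1-\langle z,c\rangle|^{-2}$. Modulo these hyperplanes, $d\Psi_c$ sends $z$ to a positive multiple of $\Psi_c(z)$. Therefore $\Psi_c\circ f$ is Legendrian, induces the same conformal structure as $f$, and has Legendrian angle
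\begin{equation}\label{angle}
\beta-4\arg(1-\langle f,c\rangle).
\end{equation}
The invariance of $\WC$ is known (\cite{Wa}, \cite{BB}). We need it in the following pointwise form.

\begin{lem}\label{invariance}
Let $|c|\leq1$ and $\phi=\langle f,c\rangle$. Where $\phi\neq1$ write $\log(1-\phi)=u+iv$. Then
\begin{equation}\label{logid}
\Delta u=\frac{1-|c|^2}{|1-\phi|^2}+\frac18|\nabla(\beta-4v)|^2-1-\frac18|\nabla\beta|^2 .
\end{equation}
In particular $\WC(\Psi_c\circ f)=\WC(f)$ for $|c|<1$.
\end{lem}
\begin{proof}
By (\ref{height}),
$$\Delta u=\re\frac{2\phi}{1-\phi}-\nabla\beta\cdot\nabla v-|\nabla u|^2+|\nabla v|^2,\qquad
|\nabla u|^2+|\nabla v|^2=\frac{|c|^2-|\phi|^2}{|1-\phi|^2}.$$
Eliminating $|\nabla u|^2$ gives (\ref{logid}). Integrating it and using (\ref{angle}) gives the invariance.
\end{proof}

\section{Legendrian tori and the Legendrian Willmore problem}
By uniformization we may take $f$ to be a conformal Legendrian immersion of
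$$T_{a,b}=\R^2/2\pi\big(\mathbb Z(1,0)+\mathbb Z(a,b)\big),\qquad b>0,$$
with coordinates $(x,y)$. From Section \ref{long} on we choose the modulus so that
\begin{equation}\label{reduced}
0\leq a\leq\tfrac12,\qquad a^2+b^2\geq1 .
\end{equation}
Then $b\geq\sqrt3/2$, with equality only for the hexagonal modulus $(\frac12,\frac{\sqrt3}2)$.

\subsection{The centre curve}
For fixed $y$ write $\av\varphi=\frac1{2\pi}\int_0^{2\pi}\varphi(x,y)\,dx$ and $\|\varphi\|^2=\av|\varphi|^2$.

\begin{defi}[\cite{NW}]
The centre curve of $f$ is the $2\pi b$-periodic curve $U(y)=\av f$ in the open unit ball of $\C^3$.
\end{defi}

We also use the following functions of $y$:
$$r=\|f-U\|=\sqrt{1-|U|^2},\qquad \rho=\|f_x\|=\|f_y\|,\qquad E=\rho^2+\tfrac18\|\beta_x\|^2 .$$
By (\ref{energies}) and the conformal invariance of the Dirichlet integral,
\begin{equation}\label{slice}
\WC(f)\geq2\pi\int_0^{2\pi b}E\,dy .
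\end{equation}

\begin{lem}\label{key}
For every $y$ we have
\begin{gather}
r\leq\rho,\qquad |U'|^2+(r')^2\leq\rho^2,\label{NWineq}\\
|U'|\leq\rho^2+\tfrac14\|\beta_x\|^2=2E-\rho^2,\label{flux}\\
|U'|\leq\sqrt2\,E.\label{flux2}
\end{gather}
In particular the length of $U$ is at most $W(f)/2\pi$.
\end{lem}
\begin{proof}
The first inequality is Wirtinger's. Differentiating $r=\|f-U\|$ gives $(r')^2\leq\|f_y-U'\|^2=\rho^2-|U'|^2$, which is the second.

If $\|\beta_x\|\geq1$, then (\ref{flux}) and (\ref{flux2}) follow from $|U'|\leq\rho$, since $\rho\leq\rho^2+\frac14$ and $\rho\leq\sqrt2(\rho^2+\frac18)$.

Suppose $\|\beta_x\|<1$. The integer $\av\beta_x$ then vanishes, so $h=e^{-i\beta/2}f$ is $2\pi$-periodic in $x$. Let $\times$ be the complex bilinear cross product. Since $(f,e_1,e_2)$ is unitary with determinant $e^{i\beta}$, we have $f\times e_1=e^{i\beta}\bar e_2$. Together with $\langle f_x,f\rangle=0$ this gives
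\begin{equation}\label{cross}
h\times h_x=\bar f_y,\qquad \|h_x\|^2=\rho^2+\tfrac14\|\beta_x\|^2 .
\end{equation}
Choose unitary coordinates in which, at the given $y$, the vector $U'$ lies on the third axis and the second component of $U$ is zero. Put $\tilde h_2=h_2-\av h_2$. By (\ref{cross}) and integration by parts,
$$|U'|=|\av(h_1\partial_xh_2-h_2\partial_xh_1)|=2|\av(\tilde h_2\,\partial_xh_1)|\leq2\|\tilde h_2\|\,\|\partial_xh_1\|.$$
We have two bounds for the first factor: $\|\tilde h_2\|\leq\|\partial_xh_2\|$, and $\|\tilde h_2\|\leq\|h_2\|=\|f_2\|\leq r\leq\rho$. The first gives $|U'|\leq\|h_x\|^2$, which is (\ref{flux}). Using both,
$$\sqrt2\,|U'|\leq2\|\tilde h_2\|^2+\|\partial_xh_1\|^2\leq\rho^2+\|h_x\|^2=2E .$$
The length bound follows from (\ref{flux}), (\ref{slice}) and (\ref{energies}).
\end{proof}

The next lemma is a variant of Hersch's balancing argument (cf.~\cite{LiY}).

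\begin{lem}\label{balance}
By composing $f$ with a suitable $\Psi_c$ we can achieve either one of the following conditions:

(i) $\int f\,dx\,dy=0$;

(ii) the smallest closed ball containing the curve $U$ is centred at the origin.
\end{lem}
\begin{proof}
Let $U_c$ be the centre curve of $\Psi_c\circ f$. As $c\to p\in\Sp^5$, the maps $\Psi_c$ converge to $-p$ locally uniformly on $\Sp^5\setminus\{p\}$. The set $f^{-1}(p)$ is finite, so $U_c\to-p$ uniformly in $y$. The mean value of $U_c$ and the centre of its smallest enclosing ball are thus continuous functions of $c$ which extend continuously to the closed ball, with boundary values $p\mapsto-p$. By degree theory each has a zero in the open ball.
\end{proof}

\subsection{Long tori}\label{long}
The following numerical facts are proved in the appendix.

\begin{lem}\label{num1}
Let $1/\sqrt2\leq R\leq0.91$, $r=\sqrt{1-R^2}$ and $\gamma=\frac35(r^2-\frac19)$. Then
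\begin{equation}\label{admissible}
0\leq\gamma\leq\frac{r^2}2,\qquad \frac{1+r}2-\frac\gamma r\geq\frac2\pi\Big(1-\gamma-\frac{\gamma R^2}3\Big),
\end{equation}
and $R+\gamma(\frac{3\pi}5-\artanh R)>0.91$.
\end{lem}

\begin{pro}\label{longtori}
If $b\geq6/5$, then $\WC(f)>4\pi^2/\sqrt3$.
\end{pro}
\begin{proof}
By Lemma \ref{invariance} we may assume (ii) of Lemma \ref{balance}. Since $2\pi/\sqrt3<3.63$, by (\ref{slice}) it suffices to show $\int E\,dy\geq3.64$. Write $R=|U|$ and $R_0=\max R$. If $R_0\leq1/\sqrt2$, then $E\geq r^2\geq\frac12$ and $\int E\,dy\geq\pi b>3.64$.

Otherwise put $R_1=\min(R_0,0.91)$. If $R_0\leq0.91$, let $\gamma$ be the constant of Lemma \ref{num1} for $R=R_0$. If $R_0>0.91$, let $\gamma=0$. In both cases (\ref{admissible}) holds at $R=R_1$, and $\gamma\leq r^2/2$ along the whole curve. Define
$$\ell(R)=R-\gamma\artanh R,\qquad \alpha=\frac2\pi\ell(R_1),\qquad\vartheta=\frac{\ell(\min(R,R_1))}{\alpha}\in\Big[0,\frac\pi2\Big],$$
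and consider the closed Lipschitz curve
$$\Theta=\Big(\sin\vartheta\,\frac UR,\ \cos\vartheta\Big)\quad\text{in }\Sp^6\subset\C^3\times\R .$$
By (ii), the origin is a convex combination of points of $U$ with $R=R_0$. At these points $\Theta=(U/R_0,0)$, so $\Theta$ lies in no open hemisphere. A closed spherical curve of length less than $2\pi$ lies in an open hemisphere (cf.~\cite{Ho}). Hence $\int|\Theta'|\,dy\geq2\pi$.

We claim that almost everywhere
\begin{equation}\label{calibration}
E\geq\gamma+\alpha|\Theta'| .
\end{equation}
On the set $\{U=0\}$ we have $\Theta'=0$ almost everywhere, and $E\geq r^2\geq\gamma$. Where $R>R_1$ we have $\gamma=0$ and $\alpha|\Theta'|\leq\frac2\pi|U'|\leq E$, by (\ref{flux2}).

Where $0<R\leq R_1$, write $|U'|^2=(R')^2+V^2$. From (\ref{NWineq}) we get $\rho^2\geq r\rho\geq\sqrt{(R')^2+r^2V^2}$. Then (\ref{flux}), the bound $\gamma\leq\gamma\rho^2/r^2$ and the triangle inequality in $\R^2$ give
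$$E-\gamma\geq\frac12|U'|+\Big(\frac12-\frac\gamma{r^2}\Big)\rho^2
\geq\Big[\Big(1-\frac\gamma{r^2}\Big)^2(R')^2+\Big(\frac{1+r}2-\frac\gamma r\Big)^2V^2\Big]^{1/2}.$$
On the other hand
$$\alpha^2|\Theta'|^2=\Big(1-\frac\gamma{r^2}\Big)^2(R')^2+\Big(\frac{\alpha\sin\vartheta}R\Big)^2V^2 ,$$
so we only have to compare the coefficients of $V^2$. Concavity of $\ell$ gives $\vartheta\geq\pi R/2R_1$. On $[0,\pi/2]$ the quotient $\sin\vartheta/\vartheta$ is a decreasing convex function of $\vartheta^2$. Therefore
$$\frac{\alpha\sin\vartheta}R=\frac{\ell(R)}R\,\frac{\sin\vartheta}{\vartheta}
\leq\Big(1-\gamma-\frac{\gamma R^2}3\Big)\Big(1-\Big(1-\frac2\pi\Big)\frac{R^2}{R_1^2}\Big)\leq\frac{1+r}2-\frac\gamma r .$$
For the last step, note that the product is convex in $R^2$ and the right side is concave in $R^2$. The two agree at $R=0$, and at $R=R_1$ the inequality is (\ref{admissible}). This proves (\ref{calibration}).

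Integrating (\ref{calibration}) we obtain
$$\int_0^{2\pi b}E\,dy\geq2\pi b\gamma+4\ell(R_1)\geq4\Big(R_1+\gamma\Big(\frac{3\pi}5-\artanh R_1\Big)\Big)\geq3.64,$$
by Lemma \ref{num1} if $R_0\leq0.91$, and trivially otherwise.
\end{proof}

\subsection{Fourier estimates}\label{fourier}
Throughout this subsection we assume
\begin{equation}\label{assume}
\int f\,dx\,dy=0,\qquad \WC(f)\leq4\pi^2s_0,\quad\text{where }s_0=1/\sqrt3 .
\end{equation}
Put
$$s=\frac{\operatorname{Area}(f)}{4\pi^2}\leq s_0,\qquad\Lambda=(2s_0-s)^2\geq\frac13 .$$
By (\ref{energies}), $W(f)\leq4\pi^2\sqrt\Lambda$. In the coordinates $\theta_1=x-ay/b$, $\theta_2=y/b$ expand
$$f=\sum_{(m,n)\in\mathbb Z^2}c_{m,n}e^{i(m\theta_1+n\theta_2)},\qquad c_{0,0}=0,\qquad\sum|c_{m,n}|^2=1 .$$
Since $\partial_{\theta_1}=\partial_x$ and $\partial_{\theta_2}=a\partial_x+b\partial_y$, conformality gives, as in \cite{MR},
\begin{equation}\label{moments}
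\sum(m^2,\,mn,\,n^2)\,|c_{m,n}|^2=\frac sb\,(1,\,a,\,a^2+b^2).
\end{equation}
Define
\begin{align*}
\xi_1&=|c_{0,1}|^2+|c_{0,-1}|^2,&\eta_1&=|\langle c_{0,1},c_{0,-1}\rangle|,\\
\xi_2&=|c_{1,0}|^2+|c_{-1,0}|^2,&\eta_2&=|\langle c_{1,0},c_{-1,0}\rangle|.
\end{align*}
The Fourier coefficient of $|f|^2=1$ at $(0,2)$ vanishes, so
\begin{equation}\label{pairs}
\eta_1\leq\sum_{(m,n)\neq(0,0)}|c_{m,n-1}|\,|c_{m,n+1}| .
\end{equation}
The same holds for $\eta_2$ with the two indices exchanged.

\begin{lem}\label{ellipse}
For $j=1,2$ we have $\xi_j\leq\Lambda+3\eta_j^2$.
\end{lem}
\begin{proof}
After a translation of $\theta_2$, the first harmonic of $U=\sum_nc_{0,n}e^{in\theta_2}$ is $\lambda_1v_1\cos\theta_2+\lambda_2v_2\sin\theta_2$, where $v_1,v_2$ are orthonormal in $\R^6$ and $\lambda_1\geq\lambda_2\geq0$. We may assume $\lambda_1>0$. We have $\xi_1=\frac12(\lambda_1^2+\lambda_2^2)$ and $\eta_1=\frac14(\lambda_1^2-\lambda_2^2)$. Put $\sigma=\frac12(\lambda_1+\lambda_2)$. Integrating $dU/d\theta_2$ against the unit vector $-v_1\sin\theta_2+v_2\cos\theta_2$ shows that $U$ has length at least $2\pi\sigma$. By Lemma \ref{key}, $\sigma^2\leq\Lambda$. Now $\eta_1\leq\sigma^2$, and $t+\eta_1^2/t$ increases for $t\geq\eta_1$. Hence
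$$\xi_1=\sigma^2+\frac{\eta_1^2}{\sigma^2}\leq\Lambda+\frac{\eta_1^2}\Lambda\leq\Lambda+3\eta_1^2 .$$
Lemma \ref{key} did not use (\ref{reduced}). So its length bound also holds for the curve obtained by averaging over $\theta_2$, and this gives the case $j=2$.
\end{proof}

Our first estimate excludes a disc of moduli which touches the hexagonal point.

\begin{pro}\label{hexagonal}
Under (\ref{assume}),
\begin{equation}\label{disc}
\Big(a-\frac12\Big)^2+\Big(b-\frac{\sqrt3}2\Big)^2\geq\frac4{3\sqrt3}\Big(b-\frac{\sqrt3}2\Big).
\end{equation}
\end{pro}
\begin{proof}
Let $Q(m,n)=m^2-mn+n^2=\frac34m^2+(n-\frac m2)^2$ and $M=(1-a+a^2+b^2)/b\geq\sqrt3$. By (\ref{moments}),
\begin{equation}\label{deficit}
\varepsilon:=\sum(Q(m,n)-1)|c_{m,n}|^2=sM-1 .
\end{equation}
Put $\nu=\sum_{|n|\geq2}|c_{0,n}|^2$ and $\tau=\sum_{m\neq0}|c_{m,n}|^2$. Then $\xi_1+\nu+\tau=1$ and $\tau\leq s/b\leq\frac23$. On nonzero indices define $d=Q-1$, except that $d(0,n)=n^2-\frac53$ for $|n|\geq2$. Thus $d\geq0$ and $\sum d\,|c|^2=\varepsilon-\frac23\nu$.

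Each term of (\ref{pairs}) belongs to a pair of indices. We discard the pairs containing $(0,0)$, which contribute nothing. In each remaining pair, call the index with larger $Q$ \emph{outer} and the other \emph{inner}; in a tie, the one with larger second coordinate is outer. No index is outer in two pairs. For a fixed index $(m,n)$, consider the sum of $1/d(\text{outer})$ over the pairs in which it is inner.
\begin{itemize}
\item If $m=0$, there is at most one such pair and its outer index has $d\geq\frac{22}3$. The sum is less than $\frac16$.
\item If $|m|=1$ and $Q(m,n)=1$, the two outer indices have $Q=3$ and $Q=7$, and the sum is $\frac12+\frac16=\frac23$. If $|m|=1$ and $Q(m,n)>1$, there is one pair and the sum is smaller.
\item If $|m|\geq2$, every outer index has $d\geq3$, so the sum is at most $\frac23$.
\end{itemize}
The Cauchy--Schwarz inequality now gives
$$\eta_1^2\leq\Big(\frac{1-\tau}6+\frac{2\tau}3\Big)\Big(\varepsilon-\frac23\nu\Big)\leq\frac12\Big(\varepsilon-\frac23\nu\Big).$$
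By Lemma \ref{ellipse},
$$1=\xi_1+\nu+\tau\leq(2s_0-s)^2+\frac sb+\frac32(sM-1).$$
The right side increases with $s\geq0$, because $\frac32M>4s_0$. We may therefore replace $s$ by $s_0$, and the resulting inequality rearranges to (\ref{disc}).
\end{proof}

Our second estimate uses both centre curves. It excludes a neighbourhood of the square modulus.

\begin{pro}\label{square}
Under (\ref{assume}), $1+a^2+b^2>2.061\,b$.
\end{pro}
\begin{proof}
Suppose not. This time put $\varepsilon=\sum(m^2+n^2-1)|c_{m,n}|^2\geq0$. By (\ref{moments}), $1+\varepsilon\leq2.061s$. Since $2.061s_0<1.19$, we get $0\leq s_0-s\leq\frac12(0.19-\varepsilon)$. As $2s_0+0.095<\frac54$, it follows that
\begin{equation}\label{Lambda}
\varepsilon\leq0.19,\qquad\Lambda\leq\tfrac13+\tfrac58(0.19-\varepsilon).
\end{equation}
For $|n|\geq2$, let $d(m,n)$ be $n^2-1$, $n^2$ or $n^2-\frac12$ according as $m=0$, $|m|=1$ or $|m|\geq2$. Put
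$$\mu=\sum_{|m|=|n|=1}|c_{m,n}|^2,\quad
\varepsilon_1=\sum_{|n|\geq2}d(m,n)|c_{m,n}|^2,\quad
\varepsilon_2=\sum_{|m|\geq2}d(n,m)|c_{m,n}|^2,$$
and $\delta=\varepsilon_1+\varepsilon_2$. Then $\varepsilon=\mu+\delta$. The sum of $|c_{m,n}|^2$ over $m^2+n^2\geq4$ is at most $\delta/3$, so
$$\tfrac12(\xi_1+\xi_2)\geq\bar\xi:=\tfrac12-\tfrac12\mu-\tfrac16\delta .$$

The terms of (\ref{pairs}) with $n=0$ add up to at most
$$\frac12\sum_{m\neq0}\big(|c_{m,1}|^2+|c_{m,-1}|^2\big)\leq p:=\frac\mu2+\frac\delta8 .$$
In each of the other pairs, call outer the index whose second coordinate has larger modulus. Again no index is outer twice. The sum of $1/d(\text{outer})$ attached to an inner index is $\frac12$ for $(\pm1,0)$, is $\frac47=\frac12+\frac1{14}$ for $(m,0)$ with $|m|\geq2$, and is at most $\frac18$ when the second coordinate is nonzero. By Cauchy--Schwarz, and symmetrically for $j=2$,
$$\eta_j\leq p+\sqrt{\kappa(\xi_j)\,\varepsilon_j},\qquad\kappa(\xi):=\frac12-\frac38(\xi+\mu)+\frac\delta{42}.$$
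Put $D(\xi)=\kappa(\xi)+\frac52p$, which is positive on $[0,1]$. Another use of Cauchy--Schwarz gives $\eta_j^2\leq D(\xi_j)(\varepsilon_j+\frac25p)$. By Lemma \ref{ellipse},
$$\frac{\xi_j-\Lambda}{D(\xi_j)}\leq3\varepsilon_j+\frac65p .$$
The left side equals $\frac83\big(D(\Lambda)/D(\xi_j)-1\big)$, an increasing convex function of $\xi_j\in[0,1]$. Averaging over $j$ we find
$$\bar\xi-\Lambda\leq D(\bar\xi)\,(0.6\mu+1.65\delta).$$
Since $\delta\leq0.19-\mu$,
$$D(\bar\xi)=\frac5{16}+\frac{17}{16}\mu+\Big(\frac38+\frac1{42}\Big)\delta\leq0.39+\frac23\mu .$$
Inserting (\ref{Lambda}) we arrive at
$$\frac16\leq\frac\mu2+\frac\delta6+\frac58(0.19-\mu-\delta)+\Big(0.39+\frac23\mu\Big)(0.6\mu+1.65\delta).$$
The right side increases with $\delta$. At $\delta=0.19-\mu$ it is at most
$$0.154+0.133\mu-0.7\mu^2<0.161<\frac16,$$
a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{tori}}
The three propositions cover every modulus except the hexagonal one, by the following lemma. It is proved in the appendix.

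\begin{lem}\label{num2}
Suppose that $(a,b)\neq(\frac12,\frac{\sqrt3}2)$ satisfies (\ref{reduced}), (\ref{disc}) and $0<b\leq\frac65$. Then $1+a^2+b^2\leq2.061\,b$.
\end{lem}

Assume $\WC(f)\leq4\pi^2/\sqrt3$. We have to show that $f$ is an embedding onto a CR image of $\T$. By Proposition \ref{longtori}, $b<6/5$. By Lemmas \ref{invariance} and \ref{balance} we may assume (\ref{assume}). Propositions \ref{hexagonal} and \ref{square} and Lemma \ref{num2} then force $(a,b)=(\frac12,\frac{\sqrt3}2)$.

Now (\ref{deficit}) reads $0\leq\varepsilon=\sqrt3s-1\leq0$. Thus $s=s_0$, which implies $\WC(f)=\operatorname{Area}(f)$, so that $\beta$ is constant. Also $\varepsilon=0$, so the only frequencies of $f$ are $\pm k_1,\pm k_2,\pm k_3$, where $k_1=(1,0)$, $k_2=(0,1)$, $k_3=(-1,-1)$. The mean value over the torus of $\det(f,\partial_{\theta_1}f,\partial_{\theta_2}f)=b|f_x|^2e^{i\beta}$ has modulus $s_0$. Computing it from the Fourier series, and applying Hadamard's inequality and the AM--GM inequality, we get
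$$s_0=3\big|\det(c_{k_1},c_{k_2},c_{k_3})+\det(c_{-k_1},c_{-k_2},c_{-k_3})\big|\leq s_0\big(t^{3/2}+(1-t)^{3/2}\big),$$
where $t=\sum_j|c_{k_j}|^2$. Hence one of the two triples vanishes, and the other consists of orthogonal vectors of length $1/\sqrt3$. So $f$ is an embedding onto a unitary image of $\T$. This proves the inequality and the equality case for $\WC$.

If $W(f)=4\pi^2/\sqrt3$, then $f$ is minimal and parametrizes $\Psi_c(\T)$ for some $c$, up to a unitary map. By (\ref{angle}), $\arg(1-\langle z,c\rangle)$ is constant on $\T$. The function $1-\langle z,c\rangle$ has mean value $1$ on $\T$, so it is real. The six functions $z_j,\bar z_j$ are linearly independent on $\T$, and hence $c=0$. The converse statements follow from Lemma \ref{invariance}. \qed

\section{Legendrian surfaces of higher genus}
In this section $\Sigma$ is oriented of genus $g$, and a line means a complex affine line in $\C^3$. For $p\in\Sp^5$ choose unitary coordinates with $p=(0,0,1)$ and define the projection from $p$,
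$$\pi_p(z)=\frac{(z_1,z_2)}{1-z_3}.$$
Two points of $\Sp^5\setminus\{p\}$ have the same image if and only if they lie on a line through $p$. On the contact hyperplane at $z$, the map $d\pi_p$ is complex linear and multiplies lengths by $|1-z_3|^{-1}$. So $Z=\pi_p\circ f$ is a conformal Lagrangian immersion of $\Sigma\setminus f^{-1}(p)$ into $\C^2$. Moreover
\begin{equation}\label{projangle}
dZ_1\wedge dZ_2=-\frac{\det(f-p,e_1,e_2)}{(1-f_3)^3}\,d\mu_f=-e^{i\beta}\frac{1-\bar f_3}{(1-f_3)^3}\,d\mu_f .
\end{equation}

\subsection{Multiplicity estimates}
The next lemma is of Li--Yau type. The inequality in (ii) goes back to Montiel and Urbano \cite{MU}, for Lagrangian surfaces in $\C P^2$; for (i) compare \cite{BB}. We include proofs, since we need strict inequalities.

\begin{lem}\label{LiYau}
Let $f:\Sigma\to\Sp^5$ be a Legendrian immersion with $g\geq1$.

(i) If $f$ is not an embedding, then $\WC(f)>8\pi$.

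(ii) If a line $L$ meets the open unit ball and $f^{-1}(L)$ has $k\geq1$ points, then $\WC(f)>2\pi k$.
\end{lem}
\begin{proof}
(i) Let $p=(0,0,1)$ have $k\geq2$ preimages. Integrate (\ref{logid}) with $c=p$ over the complement of small discs around them. By (\ref{cubic}), each boundary term tends to $-4\pi$, so
$$\WC(f)=4\pi k+\frac18\int_\Sigma|\nabla(\beta-4v)|^2d\mu_f .$$
Suppose this equals $8\pi$. Then $k=2$, and by (\ref{projangle}) the immersion $Z$ has constant Lagrangian angle. It is therefore holomorphic for another constant complex structure on $\R^4$ (cf.~\cite{HL}). Its components are meromorphic on $\Sigma$, with at most simple poles at the two preimages. As $g\geq1$, no function has just one simple pole, so these functions form a space of dimension at most two. Thus $Z$ is an affine function of one meromorphic function with two simple poles. By the Riemann--Hurwitz formula $Z$ has a branch point, a contradiction.

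(ii) By Lemma \ref{invariance} we may assume that $L$ is the third coordinate axis. Put $\phi=f_3$, $P=1-|\phi|^2$ and $\bar\phi\nabla\phi=X+iY$ with $X,Y$ real. By (\ref{height}),
$$\nabla P=-2X,\qquad|X|^2+|Y|^2=P(1-P),\qquad\Delta P=4-6P+2\nabla\beta\cdot Y .$$
It follows that
$$\Delta\log P=-2-\frac14|\nabla\beta|^2+\Big|\frac12\nabla\beta+\frac{2Y}P\Big|^2 .$$
Near each of its $k$ zeros, $P=d^2+O(d^3)$, where $d$ is the distance to the zero. Integrating as before gives $2\WC(f)\geq4\pi k$.

If equality holds, then $\im(\bar\phi\,d\phi)/P=-\frac14d\beta$ is closed on $\{P>0\}$, which means $d\phi\wedge d\bar\phi=0$. Since $|\nabla\phi|^2=P$, the kernel of $d\phi$ is a line field on $\{P>0\}$. Near a zero of $P$ it is tangent to the level curves of $P$, so it has index $1$ there. Hence $\chi(\Sigma)=k>0$, a contradiction.
\end{proof}

\subsection{Quadrisecant lines}
\begin{pro}\label{quadri}
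Let $\Sigma\subset\Sp^5$ be an embedded closed connected oriented Legendrian surface of genus $g\geq2$. Then some line meets $\Sigma$ in at least four points.
\end{pro}
\begin{proof}
Let $\mathcal C$ be the set of collinear triples in the space of ordered triples of distinct points of $\C^3$. It is a closed complex submanifold of complex codimension two, invariant under permutations. Let $\Sigma^{(3)}$ be the space of ordered triples of distinct points of $\Sigma$, and put $N_0=\Sigma^{(3)}\cap\mathcal C$.

\emph{Step 1: $N_0$ is compact.} A triple in $N_0$ lies on the circle in which its line meets $\Sp^5$. Let $\varrho\leq1$ be the radius of this circle. If two points $p,q$ of the triple subtend the angle $\omega\in(0,\pi]$, then $1-\langle q,p\rangle=\varrho^2(1-e^{\pm i\omega})$. Since $\Sigma$ is embedded, (\ref{cubic}) gives $\cot(\omega/2)\leq C|p-q|\leq2C\varrho$, with $C$ depending only on $\Sigma$. So all three angles are bounded below. One of them is at most $2\pi/3$, so $\varrho$ is bounded below too. Hence the three points stay a definite distance apart.

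\emph{Step 2: the surface of trisecants.} Fix a relatively compact, permutation invariant open neighbourhood $O$ of $N_0$ in $\Sigma^{(3)}$. By the multijet transversality theorem \cite[Chapter II]{GG}, there are embeddings $F:\Sigma\to\C^3$, arbitrarily $C^1$-close to the inclusion, such that $F\times F\times F$ is transverse to $\mathcal C$ on $\Sigma^{(3)}$. They need not be Legendrian. For $F$ close enough,
$$N=\{(p_1,p_2,p_3)\in O:\ (F(p_1),F(p_2),F(p_3))\in\mathcal C\}$$
is a closed oriented surface, possibly disconnected, lying as close to $N_0$ as we wish. Permutations preserve the orientation of $\Sigma^3$ and the complex co-orientation of $\mathcal C$. Therefore the three projections $p_j:N\to\Sigma$ have the same degree $d$.

\emph{Step 3: $|d|=2g$.} Let $p$ be a regular value of $p_1$. Then $d$ is the intersection number with $\mathcal C$ of the restriction of $F\times F\times F$ to $O\cap(\{p\}\times\Sigma^2)$. Deform $F$ linearly to the inclusion; no intersection crosses $\partial O$. Thus $d$ is the local degree of $(q,q')\mapsto\pi_p(q)-\pi_p(q')$ around its compact set of off-diagonal zeros. In other words, $d$ is twice the algebraic number of double points of the Lagrangian immersion $\pi_p:\Sigma\setminus\{p\}\to\C^2$.

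Choose coordinates with $p=(0,0,1)$ and $T_p\Sigma=\R^2$, and parametrize $\Sigma$ near $p$ by $t=\re(z_1,z_2)$. Then $(z_1,z_2)=t+O(|t|^2)$ and, by (\ref{cubic}), $1-z_3=\frac12|t|^2+O(|t|^3)$. In the coordinate $w=2t/|t|^2$ we obtain
$$\pi_p=w+G(w),\qquad G=O(1),\qquad dG=O(|w|^{-1}).$$
Cut off $G$ on an annulus $K\leq|w|\leq2K$ with $K$ large. The immersion stays totally real and its double points do not change. It now agrees with the inclusion of $\R^2$ near infinity, so it extends to an immersion of $\Sigma$ into $\Sp^4=\C^2\cup\{\infty\}$. By Whitney's formula (cf.~\cite{LaS}), the normal Euler number of such an immersion is, up to sign, twice the algebraic number of its double points.

To compute this Euler number, take a vector field on $\Sigma\setminus\{p\}$ with nondegenerate zeros which equals $\partial/\partial w_1$ near $p$. Its indices add up to $\chi(\Sigma)-2=-2g$. Multiplication by $i$ identifies the tangent bundle of $\Sigma\setminus\{p\}$ with the normal bundle, and turns the field into a normal section. Near $p$ this section is a constant vector of $i\R^2$. After rescaling it extends over $\infty$ without a zero. Hence $|d|=2g$.

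\emph{Step 4: conclusion.} Suppose that no line meets $\Sigma$ in four points. For a triple in $N$ let $L_0\subset\C^3$ be the direction of the corresponding line. The quotients $\C^3/L_0$ form a complex vector bundle $\mathcal V$ of rank two over $N$. Pull it back to $N\times\Sigma$ and consider the section
$$\sigma(p_1,p_2,p_3;q)=F(q)-F(p_1)\mod L_0 .$$
It vanishes on the three disjoint graphs $\Gamma_j=\{q=p_j\}$.

A line through two points of $\Sp^5$ is complementary to the contact hyperplanes at these points, and the contact hyperplane at $p_j$ is $T_{p_j}\Sigma\otimes\C$. Since $N_0$ is compact, $dF$ induces isomorphisms
\begin{equation}\label{iso}
p_j^*T\Sigma\otimes\C\cong\mathcal V
\end{equation}
once $F$ is close enough to the inclusion.

For such $F$ we may also assume that $\sigma$ has no zeros outside the $\Gamma_j$. Otherwise, take extra zeros for a sequence of maps $F$ converging to the inclusion, and pass to a limit. The limit triple lies in $N_0$, and by hypothesis the limit of $q$ is one of its points $p_j$. The directions of $F(q)-F(p_j)$ then subconverge to a tangent vector of $\Sigma$ at $p_j$ which lies in the limit of $L_0$. This is impossible.

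By (\ref{iso}), the derivative of $\sigma$ embeds the normal bundle $p_j^*T\Sigma$ of $\Gamma_j$ into $\mathcal V$, and the quotient is $p_j^*T\Sigma$ with the opposite orientation. Perturb $\sigma$ near $\Gamma_j$ by a small generic section of this quotient. The new zeros near $\Gamma_j$ count the Euler number of the quotient, which is $-d\chi(\Sigma)$. So the Euler number of $\mathcal V$ over $N\times\Sigma$ is $-3d\chi(\Sigma)$. But $\mathcal V$ is pulled back from a surface, so this Euler number is zero. By Step 3, $g(g-1)=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{higher}}
If $f$ is not an embedding, apply Lemma \ref{LiYau}(i). If it is, apply Proposition \ref{quadri} and Lemma \ref{LiYau}(ii) with $k\geq4$. In both cases $\WC(f)>8\pi$.

For sharpness we smooth a branched double cover of an equatorial sphere; Lamm and Sch\"atzle \cite{LSc} used this idea for tori in $\R^4$. Let $X:\Sigma\to\Sp^2\subset\R^3$ be a double cover with $2g+2$ branch points. Near a branch point, rotate so that its image is $(0,0,1)$, and take $\zeta=\zeta_1+i\zeta_2$ with $\zeta^2=(X_1+iX_2)/X_3$ as a smooth coordinate on $\Sigma$. Choose a smooth function $\psi$ on $\Sigma$ which equals $X_3^2\re\zeta^3$ near each branch point. Extend its local branches to functions on cones in $\R^3$, homogeneous of degree two, and let $D\psi$ be their Euclidean gradient. For $\epsilon>0$ put
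$$f_\epsilon=\frac{X+i\epsilon D\psi}{|X+i\epsilon D\psi|}.$$
The graph of $\epsilon D\psi$ is a Lagrangian cone, so $f_\epsilon$ is a Legendrian immersion away from the branch points. Near a branch point $f_\epsilon=F/|F|$, where
$$F=\Big(\re\zeta^2+\tfrac32i\epsilon\zeta_1,\ \ \im\zeta^2-\tfrac32i\epsilon\zeta_2,\ \ 1+\tfrac12i\epsilon\re\zeta^3\Big).$$
We compute
$$\det(F,F_{\zeta_1},F_{\zeta_2})=4|\zeta|^2+\tfrac94\epsilon^2+\epsilon P_5,$$
with $P_5$ a homogeneous polynomial of degree five in $(\zeta_1,\zeta_2,\epsilon)$. Also $|df_\epsilon|^2\leq C(|\zeta|^2+\epsilon^2)$. So, on a fixed small disc and for small $\epsilon$, the map $f_\epsilon$ is an immersion whose metric is uniformly comparable to $(|\zeta|^2+\epsilon^2)|d\zeta|^2$. Its Legendrian angle is the argument of the determinant, and has $\zeta$-derivatives of size $O(\epsilon)$. Hence $\int|H|^2d\mu\to0$ on these discs as $\epsilon\to0$. Outside them, $f_\epsilon$ converges smoothly to a totally geodesic immersion. The area tends to $8\pi$, so $W(f_\epsilon)\to8\pi$. \qed

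\subsection{Willmore Legendrian surfaces and special Lagrangian cones}
\textbf{Proof of Corollary \ref{gap}.} By \cite{LS} the surface is minimal, so $W$ is its area. The function $\det(f,e_1,e_2)^2$ does not depend on the orthonormal frame and is constant. Fixing a square root of it orients the surface. In genus zero the surface is equatorial by \cite{Luo}. In positive genus Theorems \ref{tori} and \ref{higher} apply. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{cones}.} The link of the cone is a closed minimal Legendrian surface, and the density is its area divided by $4\pi$. By Corollary \ref{gap} each component has area at least $4\pi$. So a disconnected link gives density at least $2>\pi/\sqrt3$. For a connected link the claim is Corollary \ref{gap}. \qed

\section{Appendix: Proofs of Lemmas \ref{num1} and \ref{num2}}
\textbf{Proof of Lemma \ref{num1}.} We have $\frac19<r^2\leq\frac12$, which gives $0<\gamma\leq r^2/2$. Using $1/r\geq4-4r$, $R^2\geq\frac12$ and $2/\pi<0.64$, we find
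\begin{gather*}
\frac{1+r}2-\frac\gamma r=\frac12-\frac r{10}+\frac1{15r}\geq\frac{23-11r}{30},\\
\frac2\pi\Big(1-\gamma-\frac{\gamma R^2}3\Big)\leq0.64\Big(\frac{97}{90}-\frac7{10}r^2\Big).
\end{gather*}
The difference of the right sides exceeds $0.0768-0.367r+0.448r^2$. This quadratic has negative discriminant, so (\ref{admissible}) holds.

Put $m(R)=\frac{3\pi}5-\artanh R$ and $\Phi(R)=R+\gamma m$. On our interval $m<1.01$ and $R/r^2\geq\sqrt2$. Hence
$$\Phi''=-\frac65m+\frac{12R}{5r^2}-\frac{2\gamma R}{r^4}\geq-\frac65m+\frac{7R}{5r^2}>0 .$$
At $R=0.85$ we have $m=0.6288\ldots$ and $\gamma=0.09983\ldots$, so $\Phi>0.912$ and $|\Phi'|=|1-\frac65Rm-\gamma/r^2|<0.002$. By convexity, $\Phi>0.912-0.002\cdot0.15>0.91$ on the whole interval. \qed

\medskip
\noindent\textbf{Proof of Lemma \ref{num2}.} Put $u=\frac12-a\in[0,\frac12]$ and $t=b-\frac{\sqrt3}2\in[0,0.334]$. The hypotheses give
$$u^2\geq t(0.769-t),\qquad t(\sqrt3+t)\geq u(1-u),$$
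and $t(0.769-t)$ is increasing in our range.

Suppose $u\leq0.26$. The first inequality gives $t<0.11$, and so $u^2\geq0.659t$. The second then gives $t\geq0.4u$. Thus $u^2\geq0.263u$, which forces $u=0$ and then $t=0$. This case was excluded. Hence $a<0.24$, and $b>0.97$ by (\ref{reduced}).

If $b\leq1.09$, then $1+a^2+b^2-2.061b<b^2-2.061b+1.0576$. This convex quadratic is negative at $0.97$ and at $1.09$. If $b\geq1.09$, then $t>0.22$, so $u>0.34$ and $a<0.16$. In this case $1+a^2+b^2-2.061b<b^2-2.061b+1.0256$, which is negative at $1.09$ and at $1.2$. \qed

\end{document}
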